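# The invariants of cubic forms and tensors are generated in degree $2^{\Theta(n)}$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$. For a representation $V$ of a reductive group $G$, let $\beta_G(V)$ be the least $D$ such that the invariants of degree at most $D$ generate $\mathbb C[V]^G$. Let $\sigma_G(V)\le\beta_G(V)$ be the least $D$ such that the homogeneous invariants of degrees $1,\dots,D$ define the null cone. Our main examples are
$$\mathcal F_{n,d}=S^d\mathbb C^n\ \text{ under }\mathrm{SL}_n,\qquad \mathcal T_{n,d}=(\mathbb C^n)^{\otimes d}\ \text{ under }\mathrm{SL}_n^d .$$

**Previous results.** For $3\mid n$, Derksen and Makam [DM1] proved
$$\sigma(\mathcal F_{n,3}^{\oplus4})\ge\tfrac23(4^{n/3}-1),\qquad \sigma(\mathcal T_{n,3}^{\oplus9})\ge4^{n/3}-1 .$$
In [DM2] they obtained the same bounds for $\beta$ with three forms and with five tensors, and treated positive characteristic. Derksen's upper bound [De] gives $\beta\le 2^{O(n^2)}$ in both cases. To my knowledge, these are the best previous bounds.

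**New results.** We first raise the base of the lower bound from $4^{1/3}$ to $2$, using a single form or tensor.

**Theorem A.** *For all $n\ge2$, $d\ge3$ and $\ell\ge1$,*
$$\sigma(\mathcal F_{n,d}^{\oplus\ell})\ge\frac{n(d-1)^{n-1}}{\gcd(n,d)},\qquad \sigma(\mathcal T_{n,d}^{\oplus\ell})\ge n(d-1)^{n-1}.$$

We then close the gap between $2^{\Omega(n)}$ and $2^{O(n^2)}$ by a new general upper bound.

**Theorem B.** *There is an absolute constant $C$ with the following property. Let $G$ be connected semisimple with maximal torus $T$, and let $V$ be a representation of dimension $N$. Let $\delta\ge2$ bound the degrees of all closed orbits in $V$. Then*
$$\sigma_G(V)\le C N^2\,\sigma_T(V)\,4^{\sqrt{\log_2\delta}},\qquad \beta_G(V)\le N\sigma_G(V).$$

The method of [De] gives $\sigma_G(V)\le\delta$. In our examples $\log\delta$ is of order $n^2$, while $\log\sigma_T(V)$ is of order $n$.

**Theorem C.** *There is an absolute constant $C$ such that, for all $n\ge2$ and $\ell\ge1$,*
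$$\tfrac n6\,2^n\le\sigma(\mathcal F_{n,3}^{\oplus\ell})\le\beta(\mathcal F_{n,3}^{\oplus\ell})\le C\cdot13^n,$$
$$\tfrac n2\,2^n\le\sigma(\mathcal T_{n,3}^{\oplus\ell})\le\beta(\mathcal T_{n,3}^{\oplus\ell})\le C\cdot107^n.$$
*For each fixed $d\ge3$, both $\sigma$ and $\beta$ are $2^{\Theta(n)}$ for $\mathcal T_{n,d}^{\oplus\ell}$. For $\mathcal F_{n,d}^{\oplus\ell}$ both are $d^{\Theta(n)}$, uniformly in $n,\ell$ and $d\ge3$. Moreover,*
$$d-1\le\liminf_{n\to\infty}\sigma(\mathcal F_{n,d})^{1/n}\le\limsup_{n\to\infty}\beta(\mathcal F_{n,d})^{1/n}\le b_d:=\sqrt{(d-1)^2+1}\cdot4^{\sqrt{\log_2d}}.$$

Thus no superexponential strengthening of [DM1] is possible over $\mathbb C$. Since $b_d=d^{1+o(1)}$, the exponent in Theorem A for forms is asymptotically optimal as $d\to\infty$. We do not determine the exact base for fixed $d$.

To prove Theorem B, we cut down log canonical centers through a point of $V/\!/G$, as in the work of Kollár [Ko] and Angehrn–Siu [AS] on effective base point freeness. Reaching a center of dimension at most $m$ costs a factor $\delta^{1/m}$ (Proposition 4). Each later cut roughly doubles the degree (Proposition 9). We then balance $\delta^{1/m}$ against $2^m$.

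## 2. Proof of Theorem A

We use a tensor with free support, a device going back to Dadok and Kac [DK]. Franks and Reichenbach [FR] use free supports to bound the gap in tensor scaling. For divisibility constraints on degrees of invariants, compare [BI].

Restricting to the first summand, we may assume $\ell=1$. For $1\le i<n$ and $1\le s\le d$, let $e_{i,s}$ be the basis tensor with $e_{i+1}$ in position $s$ and $e_i$ in all other positions. Define
$$p_0=0,\qquad (d-1)p_i+p_{i-1}=1\quad(1\le i<n),\qquad p_n+p_{n-1}=1 .$$
Then $0<p_i\le\frac12$ for $1\le i<n$, and $p_n>0$. Put
$$v=\sum_{i=1}^{n-1}\sqrt{p_i}\sum_{s=1}^d e_{i,s}+\sqrt{p_n}\,e_n^{\otimes d}.$$
Any two basis tensors in this sum differ in at least two positions. So in each direction the $n$ slices of $v$ are orthogonal, and they have norm $1$ by the choice of the $p_i$. The moment map therefore vanishes at $v$. By the Kempf–Ness theorem, the $\mathrm{SL}_n^d$-orbit of $v$ is closed. Since $v$ is symmetric, it lies outside the null cones of both $\mathcal T_{n,d}$ and $\mathcal F_{n,d}$.

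Let $f$ be a homogeneous invariant of degree $k>0$ with $f(v)\ne0$. Then $f$ contains a torus-invariant monomial in the coordinates that are nonzero at $v$.

*Tensors.* Let $a_{i,s}$ be the exponent of the coordinate of $e_{i,s}$ in this monomial, and put $a_{0,s}=0$. Torus invariance implies that $b=k/n$ is an integer and
$$\sum_{s'\ne s}a_{i,s'}+a_{i-1,s}=b\qquad(1\le i<n).$$
By induction on $i$, the number $a_{i,s}=a_i$ is independent of $s$. Hence
$$a_0=0,\qquad(d-1)a_i+a_{i-1}=b\qquad(1\le i<n).\tag{1}$$
This says $b-da_{i-1}=(1-d)(b-da_i)$. Thus $(d-1)^{n-1}\mid b$, and $n(d-1)^{n-1}\mid k$.

*Forms.* As a form, $v$ is a combination of the monomials $x_i^{d-1}x_{i+1}$ for $i<n$, and $x_n^d$. Let $a_i$ be the exponent of the coefficient of $x_i^{d-1}x_{i+1}$. Torus invariance gives (1) with the integer $b=dk/n$. So $n(d-1)^{n-1}\mid dk$. Since $\gcd(n(d-1)^{n-1},d)=\gcd(n,d)$, the bound follows. ∎

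## 3. Invariants of large multiplicity

In Sections 3, 5 and 6 we keep the hypotheses of Theorem B and write
$$S=\mathbb C[V],\quad R=S^G,\quad \pi:V\to X=\operatorname{Spec}R,\quad\sigma=\sigma_G(V),\quad\tau=\sigma_T(V).$$
We may assume $R\ne\mathbb C$, so $\sigma,\tau\ge1$. Each fibre of $\pi$ contains exactly one closed orbit, and $\pi$ maps closed $G$-stable sets to closed sets. A *cone* in $X$ is a closed irreducible $\mathbb C^*$-stable subset.

A *circuit* is a primitive relation $\sum a_i\omega_i=0$ among distinct weights of $V$, with positive integer coefficients and minimal support. Its *length* is $\sum a_i$. Every nonnegative relation among the weights is a nonnegative combination of circuits. The $T$-invariants are spanned by monomials, so $\tau$ is the largest length of a circuit (compare [We]).

**Lemma 1.** *We have $\sigma\le\delta$ and $\beta_G(V)\le N\sigma$.*

*Proof.* The first inequality is essentially in [De]. A nonzero closed orbit is cut out by polynomials of degree at most $\delta$. Choose one that does not vanish at $0$ and apply the Reynolds operator. The result vanishes on the orbit but not at $0$. So one of its homogeneous components of positive degree is nonzero on the orbit.

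For the second, let $f_1,\dots,f_p$ be homogeneous invariants of degrees in $[1,\sigma]$ defining the null cone. Put $\varphi=\max_i|f_i|^{1/\deg f_i}$. Let $f\in R_k$ with $k>N\sigma$. The quotient of $X\setminus\{\pi(0)\}$ by positive scalars is compact, so $|f|=O(\varphi^k)$. Hence $|f|=O(\max_i|f_i|^N)$ near $0\in V$.

The Briançon–Skoda theorem [BS] says that this estimate on $\mathbb C^N$ implies $f\in(f_1,\dots,f_p)$ locally at $0$. By homogeneity this holds in $S$, and by the Reynolds operator it holds in $R$. Thus $f$ is a polynomial in invariants of smaller degree. ∎

**Lemma 2.** *Give $z$ degree $1$. Every nonzero pole of the Hilbert series $H(t)$ of a finitely generated graded $R[z]$-module is a root of unity of order at most $\min(\sigma,\tau)$.*

*Proof.* Let $\zeta\ne0,1$ be a pole. Consider the homogeneous elements of $R[z]$ whose degree $k$ satisfies $\zeta^k\ne1$. Suppose finitely many of them, of degrees $k_i$, generate an ideal of finite colength. Their Koszul homology on the module then has finite length. So $H(t)\prod_i(1-t^{k_i})$ is a Laurent polynomial, a contradiction.

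These elements therefore have a common zero other than the vertex. One of them is $z$. So there is a nonzero closed orbit $Gv$ on which $R_k$ vanishes whenever $\zeta^k\ne1$. In particular, $\zeta$ has order at most $\sigma$.

Also $\pi(\zeta v)=\pi(v)$, so $gv=\zeta v$ for some $g\in G$. The semisimple part of $g$ satisfies the same equation. After conjugating, we may assume $g\in T$. Since $0\notin\overline{Tv}$, some homogeneous $T$-invariant $h$ of degree $k\in[1,\tau]$ is nonzero at $v$. Now $h(v)=h(gv)=\zeta^kh(v)$, so $\zeta^k=1$. ∎

**Lemma 3.** *Let $k\ge1$ and let $U\subseteq S_k$ be a $G$-submodule. Suppose $Gw$ is closed and $U$ does not vanish at $w$. Then, for some $j\ge1$, there is a homogeneous invariant $f\in(US)^j$ of degree $j(\tau+1)k$ with $f(w)\ne0$.*

*Proof.* Let $\Phi:V\to U^*$ be evaluation, and put $\Psi(u)=u^{\otimes\tau k}\otimes\Phi(u)$. This map is equivariant. Its coordinates lie in $US$ and have degree $(\tau+1)k$. It suffices to show that $\Psi(w)$ is outside the null cone, because we can then compose $\Psi$ with a homogeneous invariant that is nonzero there.

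By the Hilbert–Mumford criterion, we must show that $\Psi(u)$ is outside the $T$-null cone for every $u\in Gw$. That null cone is closed and $T$-stable, and $\overline{Tu}\subseteq Gw$. So we may assume $Tu$ is closed.

Then $0$ lies in the relative interior of the convex hull $\mathsf P$ of the weights of $u$. Each weight $\omega$ of $u$ therefore occurs in a circuit consisting of weights of $u$. This gives $-\omega\in\tau\mathsf P$. Any weight $\eta$ of the nonzero vector $\Phi(u)$ is a sum of $k$ weights of $u$, so $-\eta\in\tau k\mathsf P$. The weight polytope of $\Psi(u)$ contains $\tau k\mathsf P+\eta$, and hence contains $0$. ∎

**Proposition 4.** *Let $Gv$ be closed and let $m\ge1$ be an integer. Let $Z\ni\pi(v)$ be a cone with $\dim Z>m$. There is a homogeneous $f\in R$ with $f|_Z\ne0$ and*
$$0<\deg f\le2\tau N\delta^{1/m}\operatorname{mult}_vf,$$
*where the multiplicity is taken on $V$.*

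*Proof.* Let $\tilde Z$ be the closure of the union of the closed orbits over $Z$. It is stable under scalars, and its components are $G$-stable. One component maps onto $Z$ and so contains all these orbits. Thus $\tilde Z$ is irreducible.

Put $s=\dim Gv$. Since $v\in\tilde Z$, a general orbit in $\tilde Z$ has dimension at least $s$. Hence $N\ge\dim\tilde Z\ge s+m+1$. Noether normalization gives
$$\dim\mathbb C[\tilde Z]_k\ge\binom{k+s+m}{s+m}.$$
On an irreducible variety of dimension $s$ and degree at most $\delta$, the polynomials of degree at most $k$ span a space of dimension at most $\delta\binom{k+s}s$ [Ch]. For $k=\lfloor N\delta^{1/m}\rfloor$ we have
$$\binom{k+s+m}{s+m}\Big/\binom{k+s}{s}=\prod_{i=1}^m\Big(1+\frac{k}{s+i}\Big)\ge\Big(1+\frac kN\Big)^m>\delta .$$
So $U=\{h\in S_k:h|_{Gv}=0\}$ does not vanish on $\tilde Z$. It is therefore nonzero at some $w$ with closed orbit and $\pi(w)\in Z$. The invariant given by Lemma 3 has multiplicity at least $j$ at $v$ and degree at most $2j\tau k$. ∎

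## 4. A lemma on quasi-polynomials

A quasi-polynomial built from roots of unity of order at most $a$ can have period exponential in $a$. Under mild size conditions, its initial run of zeros is nevertheless short.

**Lemma 5.** *There is an absolute constant $C_0$ with the following property. Let $B\ge2$, and let $a,e,N$ be integers with $1\le a\le B$ and $1\le e\le N\le B$. Let*
$$u(k)=\sum_\zeta P_\zeta(k)\zeta^k,$$
*where $\zeta$ runs over the roots of unity of order at most $a$, and the $P_\zeta$ are polynomials of degree at most $e$. Suppose $|u(k)|\le(k+B)^N$ for all integers $k\ge0$. Suppose also that the coefficient of $k^e$ in $P_1$ has modulus at least $B^{-N}/e!$. Then $u(k)\ne0$ for some integer $k$ with $0\le k\le C_0\,aN\log_2B$.*

*Proof.* For a polynomial $P$ of degree at most $e$, put
$$|P|=\max_{k=0,\dots,e}|P(k)|,\qquad \nabla P(k)=P(k+1)-P(k).$$
Let $\mu=\max_\zeta|P_\zeta|$. Fix one of the roots $\xi$, and a positive integer $b\le a^2$ such that $|\zeta-\xi|\ge4/b$ for all the other roots $\zeta$. We can always take $b=a^2$. For $\xi=1$ we can take $b=a$.

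Define a second norm by $\|P\|=\sum_{j=0}^e(40b)^j|\nabla^jP(0)|$. By Newton's interpolation formula and the bound $|\nabla^jP(0)|\le2^j|P|$,
$$2^{-e}|P|\le\|P\|\le(160b)^e|P|.$$
In this norm, $\nabla$ has operator norm at most $1/(40b)$.

Consider the averaging operator
$$(\mathcal Mu)(k)=\frac1{4b}\sum_{j=0}^{4b-1}\xi^{-j}u(k+j).$$
It sends $\zeta^kP(k)$ to $\zeta^k(\mathcal M_\zeta P)(k)$, where
$$\mathcal M_\zeta=\frac1{4b}\sum_{j=0}^{4b-1}(\zeta/\xi)^j(1+\nabla)^j .$$
For $j<4b$ we have $\|(1+\nabla)^j-1\|\le\exp(1/10)-1<1/8$. For $\zeta\ne\xi$, the average of the numbers $(\zeta/\xi)^j$ has modulus at most $2/(4b|\zeta-\xi|)\le1/8$. Consequently
$$\|\mathcal M_\xi P\|\ge\tfrac12\|P\|,\qquad\|\mathcal M_\zeta P\|\le\tfrac14\|P\|\quad(\zeta\ne\xi).$$

For an integer $q\ge1$, let $U_q=\max_{0\le k\le4bq+e}|u(k)|$. Then $|\mathcal M^qu(k)|\le U_q$ for $k=0,\dots,e$. Put $\kappa=(320b)^e\le B^{11N}$. There are at most $a^2$ roots $\zeta$, so
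$$|P_\xi|\le\kappa2^q|\mathcal M_\xi^qP_\xi|\le\kappa2^q\big(U_q+a^2\kappa4^{-q}\mu\big)\le B^{24N}\big(2^qU_q+2^{-q}\mu\big).\tag{2}$$

First choose $\xi$ with $|P_\xi|=\mu$, and take $b=a^2$ and $q=\lceil25N\log_2B\rceil$. Then (2) gives
$$\mu\le2B^{24N}2^q(4a^2q+e+B)^N\le B^{C_1N}$$
for an absolute constant $C_1$.

Next take $\xi=1$, $b=a$ and $q=\lceil(C_1+27)N\log_2B\rceil$. If $U_q=0$, then (2) gives $|P_1|\le B^{-3N}$. But $|P_1|\ge2^{-e}|\nabla^eP_1(0)|\ge B^{-2N}$. Hence $U_q\ne0$, which proves the lemma. ∎

## 5. Log canonical centers on the quotient

Since $G$ is connected and has no nontrivial characters, the irreducible factors in $S$ of an invariant are invariant. So $R$ is factorial, and its primes remain prime in $S$. Likewise $\mathbb C(V)^G=\mathbb C(X)$.

Put $r=\dim X$. By factoriality, the canonical module of $X$ is generated by one $r$-form $\Omega$. This form is unique up to a scalar, and hence homogeneous. For a prime divisor $F$ over $X$, put $A(F)=1+\operatorname{ord}_F\Omega$. By Boutot's theorem [Bo], $X$ has rational singularities, so $A(F)\ge1$.

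The next lemma is a form of a result of Knop [Kn].

**Lemma 6.** *The coefficients of $\pi^*\Omega$ are polynomials of degree at most $N-r$. In particular, $\Omega$ is homogeneous of positive degree.*

*Proof.* By Rosenlicht's theorem, at a general point the tangent space of the orbit is $\ker d\pi$, of dimension $N-r$. Contract the volume form of $V$ with $N-r$ generically independent linear vector fields from $\operatorname{Lie}G$. Divide by the greatest common divisor of the coefficients. The resulting form $\theta$ has coprime coefficients of degree at most $N-r$, and $\pi^*\Omega=\phi\theta$ for a rational function $\phi$. Coprimality determines $\theta$ up to a scalar. So $\theta$ is invariant and $\phi\in\mathbb C(X)$.

Let $p\in R$ be prime. The reduced irreducible hypersurface $\{p=0\}\subset V$ maps onto $\{p=0\}\subset X$. At a general point this restricted map is a submersion, and $p$ is a local coordinate on both $V$ and $X$. So $\pi$ is a submersion there, and $p$ does not occur in $\phi$. Hence $\phi$ is constant. ∎

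Fix a nonzero closed orbit $Gv$ and put $x=\pi(v)$. We consider divisors
$$\Delta=\sum_it_i\operatorname{div}f_i,\qquad t_i\in\mathbb Q_{\ge0},\quad 0\ne f_i\in R\text{ homogeneous}.$$
Write $\deg\Delta=\sum t_i\deg f_i$ and $\operatorname{mult}_v\Delta=\sum t_i\operatorname{mult}_vf_i$.

Call $\Delta$ *admissible* if $(X,\Delta)$ is log canonical at $x$. This means that $\operatorname{ord}_F\Delta\le A(F)$ whenever the center of $F$ contains $x$. The centers of those $F$ for which equality holds are the *lc centers* through $x$.

On the log canonical locus there are finitely many lc centers, and an intersection of two is a union of lc centers [Ka, Prop. 1.5]. So there is a smallest one through $x$, which we denote by $Z(\Delta)$. If there is none, put $Z(\Delta)=X$. The connected group $\mathbb C^*$ preserves $\Delta$, and hence each of these centers. Thus $Z(\Delta)$ is a cone containing $x\ne\pi(0)$, and
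$$\dim Z(\Delta)\ge1.\tag{3}$$

**Lemma 7.** *Let $\Delta$ be admissible. Let $f\in R$ be homogeneous, with $f(x)=0$ and $f|_{Z(\Delta)}\ne0$. For some rational $t\in[0,1]$, the divisor $\Delta'=\Delta+t\operatorname{div}f$ is admissible and $Z(\Delta')\subsetneq Z(\Delta)$.*

*Proof.* Take the largest $t$ for which the pair is log canonical at $x$. It is computed on a log resolution, so it is rational. Since $f(x)=0$, we have $t\le1$. A divisor computing $t$ gives an lc center through $x$ inside $\{f=0\}$. Also $Z(\Delta)$ either equals $X$ or remains an lc center. Hence $Z(\Delta')\subseteq Z(\Delta)\cap\{f=0\}$. ∎

**Lemma 8.** *If $\Delta$ is admissible, then $\operatorname{mult}_v\Delta\le N$.*

*Proof.* For nonconstant homogeneous $f\in R$, the polynomial $df_u(u-v)=(\deg f)f(u)-\partial_vf(u)$ in $u$ is nonzero. So $d\pi_u(u-v)\ne0$ for general $u$. We can therefore choose an affine $r$-plane $\Pi$ through $v$ and $u$ such that $\Pi\to X$ is dominant and generically finite.

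Let $\nu$ be the order of vanishing at $v$ on $\Pi$. This divisorial valuation restricts on $\mathbb C(X)$ to $j\operatorname{ord}_F$, for some $j\ge1$ and some prime divisor $F$ with center $x$. Write $\pi^*\Omega|_\Pi=P\,du_1\wedge\dots\wedge du_r$. The ramification formula and Lemma 6 give
$$jA(F)=r+\operatorname{mult}_vP\le N.$$
Hence $\operatorname{mult}_v\Delta\le j\operatorname{ord}_F\Delta\le jA(F)\le N$. ∎

**Proposition 9.** *There is an absolute constant $C_2$ with the following property. Put $M=C_2\tau N^2\log_2\delta$. For every admissible $\Delta$ there is a homogeneous $f\in R$ with*
$$f|_{Z(\Delta)}\ne0,\qquad 0<\deg f\le\deg\Delta+M.$$

We use Kawamata–Viehweg vanishing [KM, Thm. 2.64] in the following form. Let $Y$ be smooth and projective, and let $\Lambda$ be a nef and big $\mathbb Q$-divisor whose fractional part has simple normal crossing (snc) support. Then $H^i(Y,K_Y+\lceil\Lambda\rceil)=0$ for $i>0$.

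*Proof.* Write $Z=Z(\Delta)$ and $c=\deg\Delta$. Identify $R[z]_k$ with $R_{\le k}$. We first prove the following.

> **Claim.** There is a graded ideal $\bigoplus_{k>c}I_k\subseteq R[z]$ such that $h(k)=\dim(I_k|_Z)$ is not identically zero, and agrees with a quasi-polynomial for **all** integers $k>c$.

*Step 1: compactification.* The normal projective variety $\bar X=\operatorname{Proj}R[z]$ is the union of $X$ and a prime divisor $X_\infty$. Let $g$ be the greatest common divisor of the degrees occurring in $R$. Then $\operatorname{ord}_{X_\infty}f=-\deg f/g$ for nonzero $f\in R$. The $\mathbb Q$-divisor $H=X_\infty/g$ cut out by $z$ is $\mathbb Q$-Cartier and ample. The closure of $\Delta$ satisfies $\bar\Delta\sim_{\mathbb Q}cH$.

Write $\mathbb C(X)=K_0(y)$, where $K_0$ is the field of degree-zero elements and $y$ is homogeneous of degree $g$. By Lemma 6, $\Omega=y^j\,(dy/y)\wedge\eta$ with $j>0$ and $\eta$ a top form of $K_0$. So $\operatorname{ord}_{X_\infty}\Omega\le-1$.

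Put $\Sigma=\operatorname{Sing}\bar X\cup X_\infty\cup\operatorname{Supp}\bar\Delta$. Choose a resolution $\rho:W\to\bar X$, by blow-ups with centers over $\Sigma$, such that $\rho^{-1}\Sigma$ is an snc divisor. Let $\mathcal E$ be the set of its components. Put $K_W=\operatorname{div}\Omega$ and $L=\rho^*H$. The divisor $L$ is effective, nef and big, with support $\rho^{-1}X_\infty$.

*Step 2: tie-breaking.* If $Z=X$, put $\Gamma=E=0$ and go to Step 3.

Otherwise $Z\subseteq\operatorname{Supp}\Delta$. Let $\mathcal E_0$ consist of those $F\in\mathcal E$ with $\rho(F)\supseteq Z$ and $\operatorname{ord}_F\Delta=A(F)$. After further blow-ups, we may assume that some member of $\mathcal E_0$ has image $\bar Z$, and that the ideal of $\bar Z$ pulls back to an invertible sheaf $\mathcal O_W(-\Theta)$. The divisor $-\Theta$ is $\rho$-nef. For $F\in\mathcal E_0$, we have $\operatorname{ord}_F\Theta>0$ exactly when $\rho(F)=\bar Z$.

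Choose an effective $\mathbb Q$-divisor $Q$ supported on $\rho^{-1}\Sigma$, with small and general coefficients, such that $-Q$ is $\rho$-ample. Then $\operatorname{ord}_F(\Theta+Q)/A(F)$ has a unique maximizer $E$ in $\mathcal E_0$, and $\rho(E)=\bar Z$. Let $\Gamma_1$ be the multiple of $\Theta+Q$ with $\operatorname{ord}_E\Gamma_1=A(E)$. Choose $b$ such that $bL-\Gamma_1$ is ample.

For small rational $\varepsilon>0$, the effective divisor $\Gamma=(1-\varepsilon)\rho^*\bar\Delta+\varepsilon\Gamma_1$ has these properties:

1. $\operatorname{ord}_E\Gamma=A(E)$, which is an integer.
2. $\operatorname{ord}_F\Gamma<A(F)$ for every other $F\in\mathcal E$ with $\rho(F)\supseteq Z$.
3. For every integer $k>c$, the divisor $kL-\Gamma\equiv(k-(1-\varepsilon)c-\varepsilon b)L+\varepsilon(bL-\Gamma_1)$ is ample.

*Step 3: the ideal.* For integers $k>c$, define
$$D_k=K_W+\lceil kL-\Gamma\rceil,\qquad I_k=H^0(W,D_k+E)\subseteq\mathbb C(X).$$
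The coefficient of $D_k+E$ along each prime divisor of $X$ is at most $0$. Along $X_\infty$ it is at most $\lceil k/g\rceil-1$. Hence $I_k\subseteq R_{\le k}$. Since $R_{\le j}=H^0(W,\lfloor jL\rfloor)$ and $D_k+\lfloor jL\rfloor\le D_{k+j}$, the $I_k$ form an ideal.

By properties 1 and 2, $D_k+E$ has nonnegative coefficient along every $F\in\mathcal E$ with $\rho(F)\supseteq Z$. Choose an element of $R$ that is nonzero on $Z$ and vanishes on $\rho(F)\cap X$ for all the other $F\in\mathcal E$. A high power of it lies in $I_k$ for large $k$. Thus $h\not\equiv0$.

If $Z=X$, vanishing gives $h(k)=\chi(W,D_k)$ for $k>c$.

If $Z\ne X$, then $E$ has coefficient $0$ in $D_k+E$. So $H^0(W,D_k)$ consists exactly of the elements of $I_k$ that vanish on $Z$. Vanishing on $W$ gives $H^1(W,D_k)=0$, and therefore $h(k)=h^0(E,(D_k+E)|_E)$. By property 1, the snc divisor $\lceil kL-\Gamma\rceil-(kL-\Gamma)$ does not contain $E$. Adjunction, property 3 and vanishing on $E$ now give
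$$h(k)=\chi\big(E,(D_k+E)|_E\big)\qquad(k>c).$$

If $jL$ is integral, then $D_{k+j}=D_k+jL$. In both cases the Euler characteristic is therefore a polynomial on each residue class modulo $j$. This proves the Claim.

*Step 4: counting.* Put $e=\dim Z\ge1$ and $a=\min(\sigma,\tau)$. The function $h$ is the Hilbert function of a finitely generated $R[z]$-module. It is nondecreasing and is $O(k^e)$. By the Claim and Lemma 2,
$$h(k)=\sum_\zeta P_\zeta(k)\zeta^k\qquad(k>c),$$
where each $\zeta$ has order at most $a$ and $\deg P_\zeta\le e$.

The ring $\mathbb C[Z]$ is finite over the subalgebra generated in degrees at most $\sigma$. So it contains $e$ algebraically independent elements of degree at most $\sigma$. Multiplying the monomials in them by a fixed nonzero element of some $I_k|_Z$ gives
$$\liminf_{k\to\infty} h(k)/k^e\ge\sigma^{-e}/e!.$$
The coefficient of $k^e$ in $P_1$ is the Cesàro limit of $h(k)/k^e$. By Lemma 1, it is at least $\delta^{-N}/e!$.

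Let $D$ be the least positive degree of a homogeneous invariant that is nonzero on $Z$. Then $D\le\sigma\le\delta$. For $c<k<D$, the elements of $I_k$ are constant on $Z$, so $h(k)\in\{0,1\}$. We may assume $D>c+1$. By monotonicity, $h$ is constant on a run of at least $(D-c-1)/2$ consecutive integers, starting at some $k_1\in(c,D)$.

Put $u(k)=h(k_1+k)-h(k_1)$ and $B=N\delta$. For $k\ge0$,
$$0\le u(k)\le\dim S_{\le k_1+k}\le(k+B)^N.$$
All hypotheses of Lemma 5 hold, so
$$(D-c-1)/2\le1+C_0\tau N\log_2(N\delta).$$
Since $\log_2(N\delta)\le N\log_2\delta$, we obtain $D\le c+M$ for a suitable absolute constant $C_2$. ∎

## 6. Proof of Theorem B

Fix a nonzero closed orbit $Gv$, put $x=\pi(v)$, and let $m\ge1$ be an integer. Start with $\Delta=0$.

*First stage.* While $\dim Z(\Delta)>m$, take $f$ from Proposition 4 and apply Lemma 7. This ends with an admissible divisor $\Delta_0$ such that $\dim Z(\Delta_0)\le m$. Summing the inequalities of Proposition 4 with the coefficients $t_i$, and using Lemma 8, we get
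$$\deg\Delta_0\le2\tau N\delta^{1/m}\operatorname{mult}_v\Delta_0\le2\tau N^2\delta^{1/m}.$$

*Second stage.* Take $f$ from Proposition 9. If $f(x)\ne0$, stop. Otherwise apply Lemma 7 and repeat. Since $t\le1$, each repetition satisfies
$$\deg\Delta'+M\le2(\deg\Delta+M).$$
Each repetition also lowers $\dim Z(\Delta)$. By (3), there are at most $m-1$ repetitions. We therefore find a homogeneous invariant that is nonzero at $v$ and has positive degree at most $2^{m-1}(\deg\Delta_0+M)$.

The closed orbit was arbitrary, so
$$\sigma\le2^{m-1}\tau N^2\big(2\delta^{1/m}+C_2\log_2\delta\big).$$
Put $\lambda=\sqrt{\log_2\delta}$ and $m=\lceil\lambda\rceil$. Then $2^{m-1}\le2^\lambda$, $\delta^{1/m}\le2^\lambda$ and $\lambda^2\le2\cdot2^\lambda$. Hence
$$\sigma\le(2+2C_2)\,\tau N^2\,4^\lambda .$$
The bound on $\beta_G(V)$ is in Lemma 1. ∎

## 7. Proof of Theorem C

The lower bounds follow from Theorem A. Let $V_0$ be $\mathcal F_{n,d}$ or $\mathcal T_{n,d}$. Weyl's polarization theorem gives $\beta(V_0^{\oplus\ell})\le\beta(V_0^{\oplus\dim V_0})$ for all $\ell$. So Theorem B yields
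$$\beta(V_0^{\oplus\ell})\le C(\dim V_0)^6\,\tau\,4^{\sqrt{\log_2\delta}}.\tag{4}$$

*Orbit degrees.* By Bézout's theorem, the image of a variety of dimension $s$ and degree $h$ under a polynomial map of degree $d$ has degree at most $hd^s$. The group $\mathrm{SL}_n$ has degree $n$ and dimension $n^2-1$. In both examples the orbit maps have degree $d$. So we may take $\delta=nd^{n^2}$ for forms and $\delta=(nd^{n^2})^d$ for tensors. Note that
$$\sqrt{\log_2(nd^{n^2})}\le n\sqrt{\log_2d}+1 .$$

*Circuits.* Represent the weights by exponent vectors $\alpha_i$, lying in $\mathbb Z^n$ for forms and in $\{0,1\}^{dn}$ for tensors. A circuit then reads $\sum a_i\alpha_i=b\,(1,\dots,1)$ with $b>0$. The $\alpha_i$ are linearly independent, since a dependence could be used to shrink the support.

For tensors, each $\alpha_i$ has Euclidean norm $\sqrt d$. Cramer's rule and Hadamard's inequality give an integral solution with $b\le d^{dn/2}$. Its length is $nb$, so $\tau\le nd^{dn/2}$.

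For forms, delete the vectors of the shape $de_j$, together with the corresponding coordinates $j$. The remaining vectors are independent and have norm at most $\sqrt{(d-1)^2+1}$. Let $\mu$ be the absolute value of a nonzero maximal minor of their matrix, with $\mu=1$ if no vectors remain. Scale the relation so that $b=d\mu$. By Cramer's rule, the coefficients of the remaining vectors are multiples of $d$. The coefficients of the deleted vectors are then integers. The length is $nb/d=n\mu$, so
$$\tau\le n\big((d-1)^2+1\big)^{n/2}.$$

*Conclusion.* Substituting into (4) gives
$$\beta(\mathcal F_{n,d}^{\oplus\ell})\le4Cn\binom{n+d-1}{d}^6b_d^{\,n},\qquad
\beta(\mathcal T_{n,d}^{\oplus\ell})\le4^{\sqrt d}C\,n^{6d+1}\Big(d^{d/2}\,4^{\sqrt{d\log_2d}}\Big)^n .$$
For $d=3$, the two bases are less than $12.9$ and $106.9$ respectively, so the polynomial factors can be absorbed into $13^n$ and $107^n$. The remaining assertions follow because $\binom{n+d-1}{d}$ is polynomial in $n$ for fixed $d$, and is always at most $(d+1)^n$. ∎

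## References

- [AS] U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles*, Invent. Math. 122 (1995).
- [BI] P. Bürgisser, C. Ikenmeyer, *Fundamental invariants of orbit closures*, J. Algebra 477 (2017).
- [Bo] J.-F. Boutot, *Singularités rationnelles et quotients par les groupes réductifs*, Invent. Math. 88 (1987).
- [BS] J. Briançon, H. Skoda, *Sur la clôture intégrale d'un idéal de germes de fonctions holomorphes en un point de $\mathbb C^n$*, C. R. Acad. Sci. Paris Sér. A 278 (1974).
- [Ch] M. Chardin, *Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique*, Bull. Soc. Math. France 117 (1989).
- [De] H. Derksen, *Polynomial bounds for rings of invariants*, Proc. Amer. Math. Soc. 129 (2001).
- [DK] J. Dadok, V. Kac, *Polar representations*, J. Algebra 92 (1985).
- [DM1] H. Derksen, V. Makam, *An exponential lower bound for the degrees of invariants of cubic forms and tensor actions*, arXiv:1902.10773.
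- [DM2] H. Derksen, V. Makam, *Polystability in positive characteristic and degree lower bounds for invariant rings*, arXiv:2107.06838.
- [FR] C. Franks, P. Reichenbach, *Barriers for recent methods in geodesic optimization*, arXiv:2102.06652.
- [Ka] Y. Kawamata, *On Fujita's freeness conjecture for 3-folds and 4-folds*, Math. Ann. 308 (1997).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
- [Kn] F. Knop, *Der kanonische Modul eines Invariantenrings*, J. Algebra 127 (1989).
- [Ko] J. Kollár, *Effective base point freeness*, Math. Ann. 296 (1993).
- [We] D. Wehlau, *Constructive invariant theory for tori*, Ann. Inst. Fourier 43 (1993).
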